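\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\avg}{\operatorname*{avg}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\sect}[1]{\bigskip\noindent\textbf{#1}\par\nopagebreak\smallskip}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}
\newcommand{\pf}{\smallskip\noindent\emph{Proof.} }
\newcommand{\qed}{\hfill$\Box$\par\smallskip}

\begin{document}

\begin{center}
\textbf{MEAN CURVATURE MOTION OF CLUSTERS WITH TETRAHEDRAL AND HIGHER JUNCTIONS}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove short-time existence, uniqueness and a continuation criterion for the motion by mean curvature of clusters of hypersurfaces in $\R^{n+1}$ with simplicial junctions of every order. In $\R^3$ this includes clusters whose triple lines meet at tetrahedral points. The initial cluster need only be $C^1$, or close to the model cones in the Lipschitz sense, and no compatibility condition is imposed. The solution is smooth up to the triple junctions and $C^{1,\alpha}$ at the higher ones. For equal tensions in $\R^3$, every $\alpha<\pi/\arccos(-1/3)-1$ is allowed, and this bound is sharp.
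\end{abstract}

\sect{0. Introduction: Clusters with junctions of all orders.}

This paper establishes local well-posedness for the motion by mean curvature of a partition of $\R^{n+1}$ whose interfaces meet along junctions of any codimension. The basic example is a polycrystal in $\R^3$. Its surfaces meet in threes along curves, and these curves meet in fours at tetrahedral points.

For planar networks the theory is well developed (\cite{BR}, \cite{MNPS}, \cite{LMPS}). For surfaces, Freire \cite{F} proved short-time existence for three graphs meeting along a curve. He assumed $C^{3+\alpha}$ data with compatible mean curvatures, obtained $C^{2+\alpha}$ solutions, and left uniqueness and continuation open. Depner, Garcke and Kohsaka \cite{DGK} removed the graph assumption and the loss of a derivative, in all dimensions. Schulze and White \cite{SW} treated smooth data in any codimension without the compatibility condition, and gave a continuation criterion in codimension one. All these results exclude points where triple junctions meet. For such data there are weak solutions (\cite{KT}, \cite{SW}), and Stuvard and Tonegawa \cite{ST} prove $C^{1,\alpha}$ regularity of weak solutions near triple junctions. Hensel and Laux \cite{HL} point out that, in the presence of tetrahedral points, even short-time existence of regular solutions had not been established. We know of no later solution of this problem.

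Two new difficulties arise at a tetrahedral point. First, the curvature can be unbounded there, so $C^{2+\alpha}$ spaces cannot be used. Second, the angle conditions along the four curves are not independent. The linearized problem has $C^1$ solutions only for boundary data in a proper subspace, and the nonlinear terms must stay in that subspace. We arrange this by expressing the angle condition through the logarithms of the surface tensions that would balance the given configuration. In these variables the constraint is exactly linear.

Several tools come from earlier work. The description of a junction by a simplex is that of Lawlor and Morgan \cite{LM}. Jacobi fields on polyhedral cones, and the static $C^{1,\alpha}$ theory, are studied by Colombo, Edelen and Spolaor \cite{CES}. Our norms combine the scale-invariant approach of Koch and Lamm \cite{KL} with the boundary weights of Gilbarg and H\"ormander \cite{GH}. The linear estimate is proved by Simon's scaling method \cite{S}. Tangential displacements are defined by non-local extension, as in \cite{F} and \cite{DGK}.

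\medskip
We now state the problem. Fix a finite set of labels, \emph{tensions} $\sigma_{ij}=\sigma_{ji}>0$ and \emph{mobilities} $\mu_{ij}=\mu_{ji}>0$. A \emph{cluster} $E$ is a family of disjoint open sets $E_i$ (the phases) whose closures cover $\R^{n+1}$. For a set $A$ of at least two labels put
$$E_A=\bigcap_{i\in A}\overline{E_i},\qquad \partial E_A=\bigcup_{A'\supsetneq A}E_{A'}.$$
The $E_{ij}$ are the \emph{faces}, the $E_{ijk}$ are the \emph{triple junctions}, and $\Gamma(E)$ is the union of the faces. The sets $E_{A'}$ with $A'\supset A$ and $|A'|=|A|+1$ are the \emph{walls} of $E_A$. Let $N_{ij}$ be the unit normal of $E_{ij}$ pointing into $E_i$. The normal velocity $V$ and the mean curvature $H$ are to satisfy
$$V=\mu_{ij}H\ \text{ on }E_{ij},\qquad \sigma_{ij}N_{ij}+\sigma_{jk}N_{jk}+\sigma_{ki}N_{ki}=0\ \text{ on }E_{ijk}.\eqno(MCM)$$

A \emph{model} $M$ with label set $J$ is given by affine functions $\ell_i$, $i\in J$, whose gradients $a_i$ are affinely independent and satisfy $|a_i-a_j|=\sigma_{ij}$. Its phases are $M_i=\{\ell_i>\ell_j\text{ for all }j\ne i\}$, with $M_i=\emptyset$ for $i\notin J$. For $n=2$ and equal tensions, the models with two, three and four labels are the plane, the triple junction and the tetrahedral cone. These are the three local shapes of soap films \cite{T}.

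A cluster $E$ is \emph{$(\eps,r)$-flat} if for every $x$ there are a model $M$ and a map $\Phi:\R^{n+1}\to\R^{n+1}$ with
$$\Phi(x)=x,\qquad \Lip(\Phi-\id)\le\eps,\qquad E_i=\Phi(M_i)\ \text{ in }B_r(x)\text{ for all }i.$$
For example, suppose $\Gamma(E)$ is compact and, near each of its points, is the image of a model under a map which is $C^1$ on each closed face and has the identity as differential at that point. Then for every $\eps>0$ the cluster is $(\eps,r)$-flat for some $r$.

A family $E(s)$ is \emph{$(\delta,\rho)$-regular at time $t$} if for every $x$ there are a model $M$ and maps $\Phi_s$, $t-\rho^2\le s\le t$, such that $\Phi_t(x)=x$, $\Lip(\Phi_s-\id)\le\delta$, $E_i(s)=\Phi_s(M_i)$ in $B_\rho(x)$, and
$$\rho^\alpha[\Phi]_{1+\alpha}\le\delta\quad\text{on each }(M_{ij}\cap B_{2\rho}(x))\times[t-\rho^2,t].$$
A \emph{regular flow} on $(0,T)$ is a family with two properties. Its open faces move smoothly with $V=\mu_{ij}H$. For every $\delta>0$ and every compact $I\subset(0,T)$ there is $\rho>0$ such that it is $(\delta,\rho)$-regular at all $t\in I$. By Lemma 1.2, the second property amounts to uniform $C^{1+\alpha}$ bounds together with the angle condition in $(MCM)$.

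Section 8 defines a number $\alpha_*=\alpha_*(n,\sigma)\in(0,1]$. We fix $\alpha\in(0,\alpha_*)$.

\head{Theorem 1.} \emph{Let $n\ge1$. There are positive constants $\eps_0<\eps_1$, $c$ and $C$, depending only on $n,\alpha,\sigma,\mu$, such that the following holds for every $(\eps,r)$-flat cluster $E^0$ with $\eps\le\eps_0$.}

\emph{(1) There is a regular flow $E(t)=G_t(E^0)$, $0<t<cr^2$, with}
$$|G_t-\id|\le C\eps\sqrt t,\qquad \Lip(G_t-\id)\le C\eps .$$
\emph{At time $t$ it is $(\eps_1,r/2)$-flat and $(C\eps,\sqrt t/2)$-regular.}

\emph{(2) Suppose a regular flow tends to $E^0$ as $t\to0$ and is $(\eps_1,r')$-flat for some $r'>0$ and all small $t$. Then it coincides with $E(t)$ as long as both are defined.}

\emph{(3) The flow has a unique maximal regular extension, on $(0,T_{\max})$. If $E(t)$ is $(\eps_0,\rho)$-flat, then $c\rho^2\le T_{\max}-t$.}

\emph{(4) Near a point where exactly three phases meet, the junction of a regular flow is smooth, and the faces are smooth up to it.}

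\head{Theorem 2.} \emph{Let $n=2$ and $\sigma_{ij}=\mu_{ij}=1$. Then}
$$\alpha_*=\frac{\pi}{\arccos(-1/3)}-1=0.644\ldots$$
\emph{There are arbitrarily small smooth perturbations of the tetrahedral cone, compactly supported in its open faces, with the following property. On some compact interval of positive times, the faces of the flow are not bounded in $C^{1,\beta}$ near the vertex for any $\beta>\alpha_*$. In particular their curvature is unbounded.}

\medskip
\emph{Notation.} We write $Q_\rho(x,t)=B_\rho(x)\times(t-\rho^2,t]$, and $[\cdot]_\alpha$ for the parabolic H\"older seminorm. The quantity $[u]_{1+\alpha}$ is $[Du]_\alpha$ plus the H\"older seminorm of $u$ in $t$ with exponent $(1+\alpha)/2$. Derivatives and seminorms are taken on each face, or stratum, separately. The distance $\dist(E,E')$ is the largest Hausdorff distance between corresponding phases. The constants $c,C$ may change from line to line, and $\eps,\delta$ are always small.

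A map $U$ on $\Gamma(E)$ with small Lipschitz constant extends to $\R^{n+1}$ with the same Lipschitz and supremum bounds. The image of $E$ under the homeomorphism $\id+U$ does not depend on the extension, since two extensions are joined by a linear homotopy. We call it the \emph{image cluster}.

\medskip
\emph{Remarks.}

(1) The hypothesis on $E^0$ is scale invariant. It involves no curvature, and the initial angles may be slightly wrong. For $C^1$ data as above, parts (1) and (2) apply with every $\eps$, so the data are attained in the Lipschitz norm. By part (3), the flow stops only when its scale of flatness tends to zero.

(2) Section 7 adds the fixed outer boundary of \cite{F}. For embedded configurations, this lowers the hypothesis of that paper to $C^1$, removes the compatibility condition, and gives uniqueness and continuation.

(3) We do not treat higher codimension, non-simplicial vertices or large violations of the angle condition. Uniqueness is proved among regular flows, not among weak solutions.

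\medskip
\emph{Outline.} Section 1 puts the angle conditions in logarithmic form. Section 2 parametrizes flat clusters over a smooth one. Section 3 solves the linear problem on a model, assuming a Liouville property. Sections 4, 5 and 6 prove existence, uniqueness and smoothness, and Section 7 treats the fixed boundary. Section 8 verifies the Liouville property and proves Theorem 2.

\sect{1. Compatibility at the junctions.}

Let $M$ be a model with label set $J$ and $m=|J|\ge2$. We assume that its \emph{spine} $M_J$ contains $0$, and put $y_i=\max_j\ell_j-\ell_i$. Modulo the spine, a point is determined by the differences of the $\ell_i$, and these can be prescribed freely. So $M_A$ is the product of the spine and an orthant with coordinates $y_l$, $l\notin A$, and
$$\dist(x,M_i)\asymp y_i(x),\qquad \dist(x,M_A)\asymp\sum_{i\in A}y_i(x).\eqno(1.1)$$
In particular, two points of $\Gamma(M)$ are joined in $\Gamma(M)$ by a path of length comparable to their distance.

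Let $r_l$ be the vector orthogonal to the spine at which $y_l=1$ and the other $y_i$ vanish. Then $\sum r_l=0$, and $M_{ij}$ is generated by the spine and the $r_l$, $l\ne i,j$. For $A\subset J$, let $M^A$ be the model defined by the $\ell_i$, $i\in A$. It agrees with $M$ in any ball that meets only phases with labels in $A$.

Let $F$ be continuous on $\Gamma(M)$, and $C^1$-close to the identity on each face. Along $M_{ijk}$ the normals $N'$ of the image faces are coplanar. They satisfy $\sigma'_{ij}N'_{ij}+\sigma'_{jk}N'_{jk}+\sigma'_{ki}N'_{ki}=0$, where $\sigma'_{ij}=|N'_{jk}\wedge N'_{ki}|$ and so on. The positive numbers $\sigma'$ with this property are unique up to a common factor. Define
$$b_{ijk}(F)=\log\frac{\sigma'_{ij}}{\sigma_{ij}}-\log\frac{\sigma'_{ik}}{\sigma_{ik}}.$$
This is a smooth function of the three differentials of $F$. The angle condition is $b(F)=0$.

To linearize, let $u$ be a continuous vector field on $\Gamma(M)$ and put $\phi_{ij}=u\cdot N_{ij}=-\phi_{ji}$. Then $\phi$ satisfies the \emph{matching condition}
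$$\sigma_{ij}\phi_{ij}+\sigma_{jk}\phi_{jk}+\sigma_{ki}\phi_{ki}=0\quad\text{on }M_{ijk}.\eqno(1.2)$$
Under $\id+\tau u$, the face $M_{ij}$ turns about this wall at the rate $\partial_\nu\phi_{ij}$, where $\nu=\nu_{ij}$ is its inner conormal. The frames $(\nu,N)$ for $ij$, $jk$, $ki$ have the same orientation. Moreover, the ratios of the sides of a triangle and its angles are equivalent local coordinates for its shape. Hence the derivative of $b$ at the identity is an operator $B\phi$ of the following form: on each wall, it is a fixed linear isomorphism applied to
$$(\partial_\nu\phi_{ij},\partial_\nu\phi_{jk},\partial_\nu\phi_{ki})\quad\text{modulo }(1,1,1).$$

A family of functions $h=(h_{ijk})$ on the triple junctions is \emph{compatible} if at each point there are numbers $s_{ij}=s_{ji}$ with
$$h_{ijk}=s_{ij}-s_{ik}$$
for all triple junctions through that point. This is a closed linear condition, and it is preserved under multiplication by a cutoff function. Let $\cA$ be the space of functions $P_{ij}=(v+Sx)\cdot N_{ij}$, with $v$ a vector and $S$ a matrix.

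\head{Lemma 1.1.} \emph{(a) $b(F)$ is compatible. Where $b(F)=0$, the differential of $F$ maps the tangent cone of $M$ onto a model.}

\emph{(b) A function that is affine on each face and satisfies (1.2) belongs to $\cA$.}

\emph{(c) $B\phi$ is compatible whenever $\phi$ is $C^1$ on each face and satisfies (1.2). Every constant compatible $h$ equals $BP$ for some $P\in\cA$.}

\pf (a) Passing to the tangent cone, we may assume that $F$ is linear on each face and that $m\ge3$. Modulo the image of the spine, the vectors $r'_l=F(r_l)$ satisfy one relation $\sum c_lr_l'=0$, with $c_l$ close to $1$. Define $a'_i$, orthogonal to the image of the spine, by
$$a'_i\cdot c_lr'_l=1/m-\delta_{il}.$$
Then $a_i'-a_j'$ is normal to $F(M_{ij})$ and close to $a_i-a_j$. So the numbers $\sigma'_{ij}=|a'_i-a'_j|$ balance all the triple junctions at once, and we take $s_{ij}=\log(\sigma'_{ij}/\sigma_{ij})$. If $b=0$, all the $s_{ij}$ are equal, and a multiple of $(a'_i)$ defines a model.

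(b) By (1.2), the numbers $\sigma_{ij}\phi_{ij}(0)$ are differences $c_i-c_j$. So they have the form $v\cdot(a_i-a_j)$. Subtracting, we may assume that $\phi$ is linear. The same argument defines $S$ on the spine. It also gives vectors $q_l$ orthogonal to the spine with $\phi_{ij}(r_l)=q_l\cdot N_{ij}$ for $i,j\ne l$. We may add any multiple of $r_l$ to $q_l$, so we can arrange $\sum q_l=0$. Put $Sr_l=q_l$.

(c) For $F=\id+\tau S$ we may take $a'_i=(\id+\tau S)^{-T}a_i$. Hence $BP$ is the compatible family given by $s_{ij}=-N_{ij}\cdot SN_{ij}$. A quadratic form can take arbitrary values on the edges of a simplex, which proves the second claim. The first follows by applying (b) to the affine approximation of $\phi$ at a point. \qed

\head{Lemma 1.2.} \emph{Suppose a family is $(\delta_0,\rho_0)$-regular at time $t$, with $\delta_0$ small, and satisfies the angle condition. Then it is $(C(\rho/\rho_0)^\alpha,\rho)$-regular at time $t$ for all $\rho\le c\rho_0$.}

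\pf Let $A$ be the set of labels present in $B_{4\rho}(x)$ at time $t$. If $|A|\ge2$, then by (1.1) there is $y\in M_A$ with $|\Phi_t(y)-x|\le C\rho$. By Lemma 1.1(a), the affine approximation $\Lambda$ of $\Phi_t$ at $y$, taken face by face, maps $\Gamma(M^A)$ onto the interface of a model. Near $x$, the differentials of $\Phi_s\circ\Lambda^{-1}$ are within $C(\rho/\rho_0)^\alpha$ of the identity. Extend these maps to $\R^{n+1}$ and translate the model. \qed

\sect{2. Parametrization over a fixed smooth cluster.}

\head{2.1. The reference cluster.}

\head{Lemma 2.1.} \emph{There is a constant $R_0$ with the following property. Let $M,M'$ be models such that, for each $i$, every point of $M_i\cap B_{R_0}$ is within $\delta$ of $M'_i$, and conversely. If $M_i$ and $M_j$ meet $B_{50}$, then}
$$|(\ell_i-\ell_j)-(\ell'_i-\ell'_j)|\le C\delta\quad\text{on }B_{50}.$$

\pf We have $y_i(0),y_j(0)\le C$. Set these two coordinates equal to zero and increase the others by a large constant. This gives a point of $M_{ij}$, at bounded distance from $0$, whose distance from the other phases is at least $3$. In the unit ball about this point, the zero sets of $\ell_i-\ell_j$ and $\ell_i'-\ell_j'$ are $C\delta$-close and have the same coorientation. Both gradients have length $\sigma_{ij}$. \qed

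Suppose that functions $w_i$, $i\in J$, have differences close to those of the $\ell_i$. Define $\xi(x)$ in the span of the $a_i-a_j$ by
$$(a_i-a_j)\cdot\xi=(w_i-w_j)-(\ell_i-\ell_j).\eqno(2.1)$$
Then $\id+\xi$ carries the set $\{w_i>w_j\text{ for all }j\ne i\}$ to $M^J_i$. In particular, in Lemma 2.1 the two models differ in $B_{40}$ by an affine map that is $C\delta$-close to the identity.

After rescaling, we assume from now on that $E^0$ is $(\eps,R)$-flat, where $R=2R_0+100$. Fix a maximal $1$-separated set of points $p$, a partition of unity $\chi_p$ subordinate to the balls $B_2(p)$, and cutoffs $\tilde\chi_p$ supported in $B_4(p)$ and equal to $1$ on $B_3(p)$. Their derivatives are uniformly bounded.

\head{Lemma 2.2.} \emph{There is a cluster $Z$ with $\dist(Z,E^0)\le C\eps$ and the following property. For each $x_0$ there are a model $M$ and a smooth chart $\Psi$ with $\|\Psi-\id\|_{C^4(B_{15}(x_0))}\le C\eps$ and $Z=\Psi(M)$ in $B_{10}(x_0)$.}

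\pf Let $\ell_i^p$ define the model of $E^0$ at $p$, with $\ell^p_i=-\infty$ for absent labels. Put $w_i=\sum\chi_p\ell_i^p$, summing where $\chi_p>0$, and let $Z_i=\{w_i>w_j\text{ for all }j\ne i\}$.

Let $\ell_i$ define the model at $x_0$, and let $J$ consist of the labels whose model phases meet $B_{30}(x_0)$. Take $x\in B_{20}(x_0)\cap\overline{E^0_i}$ and $j\notin J$. Then $i\in J$ and $\dist(x,E^0_j)\ge9$. By (1.1), $\ell^p_i(x)>\ell^p_j(x)$ whenever $\chi_p(x)>0$. So only labels in $J$ can maximize $w$ in $B_{20}(x_0)$.

For $i,j\in J$, Lemma 2.1 shows that $w_i-w_j$ is $C\eps$-close to $\ell_i-\ell_j$ in $C^4(B_{20}(x_0))$. Take $\Psi=(\id+\xi)^{-1}$, with $\xi$ from (2.1). Near $x_0$, both $Z$ and $E^0$ are within $C\eps$ of the same model. \qed

Let $P_A(x)$ be the orthogonal projection onto the tangent space of $Z_A$. In a chart, $P_A$ and the normals $N^Z_{ij}$ of $Z$ are $C\eps$-close in $C^3$ to those of the model. The vector $(1-P_A)u$ is a linear combination, with smooth coefficients, of the numbers $u\cdot N^Z_{ij}$, $i,j\in A$.

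\head{2.2. Norms and extension operators.} Let $T\le1$. For functions on $M_A\times(0,T]$, with the seminorms below taken over $M_A\times[\tau/2,\tau]$, put
$$|g|_0=\sup|g|+\sup_\tau\tau^{\alpha/2}[g]_\alpha,\qquad
|u|_1=\sup\frac{|u|}{\sqrt t}+\sup|Du|+\sup_\tau\tau^{\alpha/2}[u]_{1+\alpha}.$$
On a face, let $d=\min\{\dist(x,\partial M_{ij}),\sqrt t\}$ and put
$$\|f\|_0=\sup_{(x,t)}t^{\alpha/2}d^{1-\alpha}\big(|f(x,t)|+d^\alpha[f]_{\alpha;Q_{d/2}(x,t)}\big),$$
$$\|u\|=|u|_1+\|D^2u\|_0+\|\partial_tu\|_0 .$$
We write $\|U\|_*$ for the last norm with $\sup|U|$ in place of $\sup|U|/\sqrt t$. On $\Gamma(M)$ we take the maximum over the faces. On $Z$ we take the supremum over the charts at the points $p$, restricted to $B_5(p)$. Vector fields are always continuous across junctions. The space $\mathbb Y$ consists of the pairs $(f,h)$ with $h$ compatible, $f_{ij}=-f_{ji}$, and $\|f\|_0+|h|_0<\infty$. Directly from the definitions,
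$$\|gf\|_0\le C|g|_0\|f\|_0,\qquad \|g\|_0\le C\sqrt T|g|_0,\qquad |u|_0\le C\sqrt T|u|_1.\eqno(2.2)$$

A continuous function $g$ on $\partial M_A$ extends to $M_A$ by
$$\Ext g=\sum_{I\ne\emptyset}(-1)^{|I|+1}g\circ\pi_I,$$
where $\pi_I$ sets the coordinates $y_l$, $l\in I$, equal to zero. This operator is bounded in the supremum norm, in the Lipschitz seminorm and in $|\cdot|_1$.

On a face we also need a \emph{regularized} extension. Take a Whitney partition of unity $\{\theta\}$ for the open face times $(0,T]$, adapted to parabolic cylinders of radius comparable to $d$. Replace $e=\Ext g$ by $\sum\theta P_\theta$, where $P_\theta$ is the first-order Taylor polynomial of $e$ in $x$ at the center of the cylinder. On its cylinder, $P_\theta$ differs from $e$, and from the neighboring polynomials, by at most $C|e|_1t^{-\alpha/2}d^{1+\alpha}$. The usual Whitney estimates then show that the new function has the same value and gradient as $e$ on $\partial M_{ij}$, and that its norm $\|\cdot\|$ is at most $C|g|_1$.

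On $Z_A$ we use $\sum\tilde\chi_p\Ext(\chi_pg)$, computed in the charts, and likewise for the regularized extension.

\head{2.3. Matching two clusters.}

\head{Lemma 2.3.} \emph{Let $\eps\le\delta$ and $0<\rho\le1$. Let $F^1=\id+U$ on $\Gamma(Z)$, with $|U|+\Lip U\le\delta$, and let $E^1$ be the image cluster. Let $E^2$ be $(\delta,\rho)$-flat, with $\dist(E^1,E^2)\le\delta\rho$. Then there is $u$ with $|u|\le C\delta\rho$ and $\Lip u\le C\delta$ such that $F^1+u$ has image cluster $E^2$, and}
$$P_Au=P_Ae_A\ \text{ on each }Z_A,\qquad e_A=\Ext(u|_{\partial Z_A}).\eqno(2.3)$$
\emph{One may use for $e_A$ any other extension with $|e_A|\le C\delta\rho$ and $\Lip e_A\le C\delta$.}

\pf We use descending induction on $|A|$. Suppose $u$ is known on $\partial Z_A$, and put $G=F^1+e_A$. We will define $(F^1+u)(x)$ as the unique point of $E^2_A$ which lies in $G(x)+\ker P_A(x)$ and within $c\rho$ of $F^1(x)$.

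Work in a chart $\Psi$, in a ball $B_{c\rho}(y_0)$, and discard the labels that are absent nearby. Apply Lemma 2.1 and (2.1) at scale $\rho/C$. Near $F^1(\Psi(y_0))$ we obtain $E^2=\Phi(M)$, with the same model as in the chart, where $\Lip(\Phi-\id)\le C\delta$ and $|\Phi-F^1\circ\Psi|\le C\delta\rho$. We seek $\psi(y)$ in the affine span of $M_A$ with
$$P_A(\Psi(y))\big[\Phi(\psi(y))-G(\Psi(y))\big]=0.\eqno(2.4)$$
Since $P_A\circ\Psi$ is $C\delta$-close to a constant projection, the contraction principle gives exactly one solution. The function $\eta=\psi-\id$ satisfies $|\eta|\le C\delta\rho$ and $\Lip\eta\le C\delta$.

On the walls, uniqueness shows that $\psi$ is the map constructed earlier. Hence the coordinate $\eta_l$ vanishes where $y_l=0$. It follows that $y_l+\eta_l\ge0$ in a smaller ball: use the Lipschitz bound near the wall and the supremum bound away from it. So $\psi$ takes values in $M_A$, and $\Phi(\psi(y))$ is the required point. Its description does not involve the chart.

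Given $z\in M_A$ near $y_0$, solve $y=z-\eta(y^+)$ by contraction, where $y^+$ has coordinates $\max(y_l,0)$. A negative $y_l$ would give $z_l=y_l<0$. So $y\in M_A$ and $\psi(y)=z$. By (1.1), every point of $E^2_A$ is within $C\delta\rho$ of $E_A^1$. Thus $F^1+u$ maps $Z_A$ onto $E^2_A$, which completes the induction.

The image cluster and $E^2$ have the same interface. Each component of its complement contains a point at distance at least $c\rho$ from it, and there the two labels agree. \qed

Taking $F^1=\id$ and $\rho=1$, we obtain a parametrization $F_0=\id+U_0$ of $E^0$ over $Z$ with
$$|U_0|+\Lip U_0\le C\eps.\eqno(2.5)$$

\sect{3. The linear system on a model.}

On the face $M_{ij}$ let $L=\mu_{ij}^{-1}\partial_t-\Delta$, and let $d\sigma$ be $\sigma_{ij}$ times the area measure. We consider
$$L\phi=f,\qquad B\phi=h,\qquad \phi\text{ satisfies (1.2)}.\eqno(LPDE)$$
On each wall, $B\phi=h$ prescribes the three conormal derivatives up to a common additive function. Let $\tilde h$ be a representative that is linear in $h$. A \emph{weak solution} is a function $\phi$, locally in $L^2_tH^1_x$, which satisfies (1.2) and
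$$\int(\mu^{-1}\partial_t\phi\,\psi+D\phi\cdot D\psi-f\psi)\,d\sigma
=-\sum_{\rm walls}\int\sum_{\rm cyclic}\sigma_{ij}\tilde h_{ij}\psi_{ij}$$
for all compactly supported $\psi\in H^1$ satisfying (1.2). Time derivatives are taken in the sense of distributions.

Let $d_1=\min\{\dist(x,\partial M_{ij}),1\}$. Integrating the trace inequality over hyperplanes parallel to the walls gives
$$\int d_1^{\alpha-1}|\psi|\,d\sigma\le C\int(|\psi|+|D\psi|)\,d\sigma.\eqno(3.1)$$
So the usual energy and Caccioppoli inequalities hold when $|f|\le Cd_1^{\alpha-1}$ and $h$ is bounded.

The next result replaces the complementarity condition of the classical theory. It is proved in Section 8.

\head{Proposition 3.1.} \emph{Let $\psi$ be a weak solution on $\Gamma(M)\times(-\infty,0]$ with $f=h=0$. If $\avg_{Q_\rho}\psi^2\le C\rho^{2+2\alpha}$ for all large $\rho$, then $\psi\in\cA$.}

\head{Proposition 3.2.} \emph{Let $\phi$ be a weak solution in $Q_1$, with $h$ compatible. Suppose that}
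$$\|\phi\|_{L^2(Q_1)}\le1,\qquad |f|\le d_1^{\alpha-1},\qquad \sup|h|+[h]_\alpha\le1 .$$
\emph{Then $\sup(|\phi|+|D\phi|)+[\phi]_{1+\alpha}\le C$ on each closed face in $Q_{1/2}$. Here the cylinders may be centered at any point of $\Gamma(M)$.}

\pf For $X=(x,t)\in Q_{1/2}$ with $x\in\Gamma(M)$, and $\rho\le1/2$, put
$$e(\rho)^2=\min_{P\in\cA}\avg_{Q_\rho(X)}|\phi-P|^2 .$$
The faces are convex cones. So, by Campanato's characterization of H\"older spaces, it is enough to prove $e(\rho)\le C\rho^{1+\alpha}$.

Suppose this fails. Maximizing $\rho^{-1-\alpha}e(\rho)$ over suitable intervals $[\rho',1/2]$, we find solutions $\phi_k$, points $X_k=(x_k,t_k)$ and radii $\rho_k$ with
$$\Theta_k:=\rho_k^{-1-\alpha}e_k(\rho_k)\to\infty,\qquad e_k(\rho)\le\Theta_k\rho^{1+\alpha}\quad(\rho_k\le\rho\le1/2).$$
The $L^2$ bound forces $\rho_k\to0$.

Pass to a subsequence along which the model is fixed and each $\dist(x_k,M_i)/\rho_k$ either stays bounded or tends to infinity. Let $A$ be the set of labels of the first kind. By (1.1), there are $R_1\ge1$ and $x_k'\in M_A$ with $|x'_k-x_k|\le R_1\rho_k$. Let $P_k$ be optimal at radius $2R_1\rho_k$, and put
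$$\psi_k(x,t)=\Theta_k^{-1}\rho_k^{-1-\alpha}(\phi_k-P_k)(x_k'+\rho_kx,\,t_k+\rho_k^2t).$$
On each fixed ball the rescaled model is eventually $M^A$. Each face $M_{ij}$ with $i,j\in A$ occupies a definite fraction of $B_\rho(x_k)$ for $\rho\ge2R_1\rho_k$. We may therefore compare the optimal functions at successive dyadic radii. This gives, for each fixed $\rho\ge1$ and all large $k$,
$$\avg_{Q_\rho}\psi_k^2\le C_1\rho^{2+2\alpha},$$
with $C_1$ independent of $\rho$ and $k$.

The data of $\psi_k$ satisfy $|f_k|\le\Theta_k^{-1}d_1^{\alpha-1}$ and $h_k=c_k+o(1)$, locally uniformly. Here $c_k$ is a multiple of the constant $h(x_k',t_k)-BP_k$, so it is compatible. The $c_k$ are bounded. To see this, test the equation with functions supported near an interior point of a wall and independent of the conormal variable near that wall, and move all derivatives onto the test function.

By the Caccioppoli inequality and the Aubin--Lions lemma, a subsequence of $\psi_k$ converges in $L^2_{\rm loc}$, up to $t=0$. The limit $\psi$ is a weak solution on $M^A$ with $f=0$ and constant compatible $h$. By Lemma 1.1(c) and Proposition 3.1, $\psi\in\cA$. But $\psi_k$ has mean square distance $1$ from $\cA$ on the rescaled cylinder $Q_{\rho_k}(X_k)$, which stays in a bounded set. This is a contradiction. \qed

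\head{Proposition 3.3.} \emph{For $(f,h)\in\mathbb Y$, the system $(LPDE)$ has a unique solution with $\|\phi\|<\infty$. It satisfies $\|\phi\|\le C\|(f,h)\|_{\mathbb Y}$, with $C$ independent of $T$. Moreover, there is a vector field $u$, linear in $\phi$, with $u\cdot N_{ij}=\phi_{ij}$ and $\|u\|\le C\|\phi\|$.}

\pf Assume $\|(f,h)\|_{\mathbb Y}\le1$. To estimate a solution at $(x_0,t_0)$, rescale so that $t_0=1$. Then $|f|\le t^{-1/2}+t^{-\alpha/2}d_1^{\alpha-1}$. Test with $\phi e^{-|x-x_0|}$ and use (3.1). The quantity $\mathcal E(t)=\int\mu^{-1}\phi^2e^{-|x-x_0|}d\sigma$ satisfies
$$\mathcal E'\le Ct^{-1/2}\mathcal E+C(t^{-1/2}+t^{-\alpha}),\qquad \mathcal E(0)=0.$$
So $\mathcal E\le C$ on $[0,1]$. Proposition 3.2, applied in $Q_{1/2}(x_0,1)$, now bounds $|\phi|_1$. Next apply the interior Schauder estimate, on cylinders of radius comparable to $d$, to $\phi$ minus its first-order Taylor polynomial in $x$. This bounds $\|D^2\phi\|_0+\|\partial_t\phi\|_0$.

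When $\|\phi\|<\infty$, the second derivatives are integrable up to the walls, so weak and pointwise solutions are the same. The estimate therefore gives uniqueness. For data compactly supported in $\Gamma(M)\times(0,T]$, Galerkin's method gives a weak solution. General data follow by cutting off in $x$ and at small times, and applying the Arzel\`a--Ascoli theorem.

To construct $u$, let $n_A$ be the vector field normal to $M_A$ with $n_A\cdot N_{ij}=\phi_{ij}$ for $i,j\in A$. It exists by (1.2). By descending induction on $|A|$, define $u$ on $M_A$ as $n_A$ plus the tangential part of $\Ext(u|_{\partial M_A})$. On the faces use the regularized extension. On $\partial M_A$ the normal part of $u$ is already $n_A$, so $u$ is continuous. The bound follows from 2.2. \qed

\sect{4. The fixed-point argument.}

For $F=\id+U$ on $\Gamma(Z)\times(0,T]$, with $\|U\|_*\le\delta$ and $\eps\le\delta$, put
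$$\cP(F)=\big(N\cdot(\mu^{-1}\partial_tF-g^{ab}\partial^2_{ab}F),\ b(F)\big).$$
Here $N$ and $g$ are the unit normal and the induced metric of $F$. The first component is $\mu^{-1}V-H$. So $\cP$ does not depend on the chart, and $\cP(F)=0$ is the system $(MCM)$. By Lemma 1.1(a), \emph{$\cP$ takes values in the linear space $\mathbb Y$.}

In a chart, $F\circ\Psi=\id+W$ with $\|W\|_*\le C\delta$. The first component of $\cP$ is linear in $(\partial_tW,D^2W)$, with coefficients that are smooth functions of $DW$. The second is a smooth function of $DW$ that vanishes at $0$. By (2.2), $\cP$ is continuously differentiable and $\|\cP(F)\|_{\mathbb Y}\le C\delta$. Moreover, in each chart,
$$\|D\cP(F)u-(L\phi,B\phi)\|_{\mathbb Y}\le C\delta\|u\|,\qquad \phi_{ij}=(u\circ\Psi)\cdot N_{ij},\eqno(4.1)$$
where $N_{ij}$ is the constant normal of the model. Also by (2.2), for a cutoff $\chi$,
$$\|(L,B)(\chi\phi)-\chi(L,B)\phi\|_{\mathbb Y}\le C\sqrt T\|\phi\|.\eqno(4.2)$$

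Given $y\in\mathbb Y$, let $u_p$ be the vector field of Proposition 3.3 for the data $\chi_py$, in the chart at $p$. Put $Ky=\sum\tilde\chi_pu_p$. The supports have bounded overlap, so $\|Ky\|\le C\|y\|_{\mathbb Y}$. Applying (4.1) and (4.2) to each term of the sum gives
$$\|D\cP(F)Ky-y\|_{\mathbb Y}\le C(\delta+\sqrt T)\|y\|_{\mathbb Y}.\eqno(4.3)$$

Extend the map $U_0$ of (2.5) to $\R^{n+1}$, and let $\bar U(\cdot,t)$ be its mollification at scale $\sqrt t$. Then $\|\bar U\|_*\le C\eps$ and $|\bar U-U_0|\le C\eps\sqrt t$. Put $\bar F=\id+\bar U$, so that $\|\cP(\bar F)\|_{\mathbb Y}\le C_2\eps$. Consider the map
$$y\mapsto y-\cP(\bar F+Ky)$$
on the ball of radius $2C_2\eps$ in $\mathbb Y$. By (4.3), its Lipschitz constant is at most $C(\eps+\sqrt T)$. Fix $T$, and require $\eps$ to be small, so that this is at most $1/2$. The map then preserves the ball and has a fixed point $y$.

The map $F=\bar F+Ky$ satisfies
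$$\cP(F)=0,\qquad\|F-\id\|_*\le C\eps,\qquad |F-F_0|\le C\eps\sqrt t .$$
Let $E(t)$ be the image cluster of $F(\cdot,t)$, and let $G_t$ extend $F(\cdot,t)\circ F_0^{-1}$. The open faces are smooth by interior regularity. The maps $F\circ\Psi$ show that the family is $(C\eps,\sqrt t/2)$-regular at time $t$. By Lemma 1.2 it is a regular flow. The bounds on $G_t$ show that $E(t)$ is $(C\eps,R/2)$-flat. Undoing the scaling proves Theorem 1(1), provided $C\eps_0\le\eps_1$. The constant $\eps_1$ is chosen in the next section.

\sect{5. Uniqueness and continuation.}

\head{Proposition 5.1.} \emph{There is $\delta_0>0$ with the following property. Let $E^0$ be $(\delta,r)$-flat with $\delta\le\delta_0$, and let $T'<cr^2$. Let $E^2(t)$ be a regular flow which, at each $t\in(0,T']$, is $(\delta,\sqrt t/3)$-regular and satisfies $\dist(E^2(t),E^0)\le\delta\sqrt t$. Then on $(0,T']$ it is the flow constructed in Section 4.}

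\pf Normalize $r=R$, and let $F^1$ be the solution of Section 4. At each time apply Lemma 2.3, with $\rho=\sqrt t/3$ and with $C\delta$ in place of $\delta$. On the faces use the regularized extension. We obtain a parametrization $F^2=F^1+u$ of $E^2(t)$.

We first show that $\|u\|\le C\delta$. Suppose $|u|_1\le C\delta$ on $\partial Z_A$. Then $|e_A|_1\le C\delta$. In (2.4) we may take for $\Phi$ the maps $\Phi_s$ from the definition of regularity, on a cylinder of radius $c\sqrt t$. They are $C^{1+\alpha}$ on $M_A$, with small scaled norm. Differentiating (2.4) in $y$, and taking differences in $y$ and $t$, gives $|u|_1\le C\delta$ on $Z_A$. By induction this holds on all strata.

Now take $(x,t)$ in an open face. In a cylinder of radius $cd$ about $(F^2(x,t),t)$, the face of $E^2$ is the graph of a solution $w$ of the mean curvature flow equation. We have $|Dw|\le C\delta$ and $[w]_{1+\alpha}\le C\delta t^{-\alpha/2}$. Interior Schauder estimates give
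$$|D^j\partial_t^lw|\le C\delta t^{-\alpha/2}d^{1+\alpha-j-2l}\qquad(2\le j+2l\le4).\eqno(5.1)$$
The point $F^2(x,t)$ is the intersection of this graph with the line through $(F^1+e_A)(x,t)$ in the direction $N^Z(x)$. Since $\|F^1+e_A-\id\|_*\le C\delta$, implicit differentiation gives $\|u\|\le C\delta$.

Both $F^1$ and $F^2$ solve $\cP=0$, so $\int_0^1D\cP(F^1+su)u\,ds=0$. Apply (4.1), (4.2) and Proposition 3.3 to $\tilde\chi_p\phi$ in each chart. Its boundary data are compatible by Lemma 1.1(c). Since $N^Z_{ij}$ is $C\delta$-close to $N_{ij}$, we obtain
$$\|u\cdot N^Z\|\le C(\delta+\sqrt T)\|u\|.$$
On $Z_A$, the normal part of $u$ is controlled by $u\cdot N^Z$. By (2.3), the tangential part is controlled by $u|_{\partial Z_A}$. Descending induction on $|A|$ gives $\|u\|\le C\|u\cdot N^Z\|$. If $\delta_0$ and the constant $T$ of Section 4 are small enough, then $u=0$. \qed

Let $E^2$ be a regular flow, and suppose $E^2(s)$ is $(\delta_0,r)$-flat at some time $s>0$. The flow is uniformly $C^{1+\alpha}$ near time $s$. So $E^2(s+t)$ satisfies the hypotheses of Proposition 5.1 for small $t$, and agrees for a short time with the flow constructed from $E^2(s)$. Every time slice of a regular flow is $(\delta_0,r)$-flat for some $r$. Hence two regular flows that agree at one time agree a little longer. By continuity they agree at all later times. It follows that
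$$E^2(s+t)\text{ is the flow constructed from }E^2(s),\text{ for all }t<cr^2\eqno(5.2)$$
for which it is defined. This proves Theorem 1(3).

For part (2), let $E^2$ be a competitor. Apply (5.2) with radius $r'$, at times $s\to0$. The estimates of Section 4 show that, for $2s<t<cr'^2$, the flow is $(C\eps_1,\sqrt t/3)$-regular at time $t$ and
$$\dist(E^2(t),E^2(s))\le C\eps_1\sqrt t.$$
Letting $s\to0$, we obtain the hypotheses of Proposition 5.1, provided $C\eps_1\le\delta_0$. This fixes $\eps_1$, and then $\eps_0$. The two flows agree for small times, and hence for all times.

\sect{6. Smoothness along the triple junctions.}

We prove Theorem 1(4), using a change of variables of the hodograph type of \cite{KNS}. After rescaling, the flow is $(\delta,C)$-regular near the given point, for a model with three labels and with $\delta$ as small as we wish. Identify the three model faces with the half-space $\{(s,z):s\ge0,\ z\in\R^{n-1}\}$.

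Choose linear maps $u_{ij}$ from $\R^3$ to the plane of the normals, such that $u_{ij}(\phi)\cdot N_{ij}=\phi_{ij}$ and such that the three maps agree when (1.2) holds. Each face of the flow is the graph of a function $w_{ij}$, small in $C^{1+\alpha}$, over a domain in the hyperplane of $M_{ij}$. Extend these functions with small Lipschitz constant, and solve the three equations
$$\phi_{ij}=w_{ij}\big(s+u_{ij}(\phi)\cdot\nu_{ij},\,z,\,t\big)$$
by contraction. At $s=0$ the solution is given by the point of the junction with coordinate $z$, so it satisfies (1.2). The first argument of $w_{ij}$ increases with $s$. Thus $F=\id+u(\phi)$ parametrizes the three faces. By (5.1), $\phi$ is locally small in $\|\cdot\|$, on a unit time interval away from the initial time. The system $\cP(F)=0$ for $\phi$ is invariant under translations in $z$ and $t$.

Let $v$ be the difference between $\phi$ and such a translate by $\tau$. It solves the linear system obtained by averaging $D\cP$. Let $\chi$ be a cutoff in space and time. Apply Proposition 3.3 to $\chi v$, and absorb the error in (4.1). This bounds $\|\chi v\|$ by the commutator terms, that is, by $C(|v|_0+\|Dv\|_0)$ on the support of $\chi$. Constants solve the interior equations. So interior Schauder estimates bound $\|Dv\|_0$ by $C[v]_\alpha$ on a slightly larger set $Q$. Hence
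$$\|\chi v\|\le C\|v\|_{C^{\alpha,\alpha/2}(Q)}.\eqno(6.1)$$

For translations in $z$, the right side is $O(|\tau|)$. So $D_z\phi$ has locally finite norm $\|\cdot\|$. For translations in $t$, it is $O(|\tau|^{1/2})$. Then the second differences in time of $\phi$ and $D\phi$ are $O(|\tau|^{1+\alpha/2})$ and $O(|\tau|^{(1+\alpha)/2})$, which gives $\partial_t\phi\in C^{\alpha,\alpha/2}$. The right side of (6.1) is therefore $O(|\tau|)$, and $\partial_t\phi$ also has locally finite norm.

A derivative of order $k\ge1$ in $(z,t)$ solves the linearized system, with a right side made of derivatives of lower order. If all derivatives of order at most $k$ have locally finite norm, then its differences solve the linearized system with a right side that is $O(|\tau|)$ in $\mathbb Y$. The same argument then gives the derivatives of order $k+1$. Finally, the equations can be solved for $\partial_s^2\phi$, and this gives all the remaining derivatives.

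\sect{7. The fixed boundary.}

Let $\Omega\subset\R^n$ be a bounded domain with $C^{3+\alpha}$ boundary, and let $\varrho$ be the signed distance to $\partial\Omega\times\R$. We consider clusters in $\Omega\times\R$ whose faces meet the boundary orthogonally and whose junctions stay away from it. In the definitions of flatness and regularity, a ball that meets the boundary is compared with a \emph{half-model}. This is a model with at most two labels, cut by a half-space whose inner normal $e$ is tangent to the face. The map $\Phi$ must carry the half-space to $\Omega\times\R$ in the ball.

\head{Proposition 7.1.} \emph{Theorem 1 holds in $\Omega\times\R$, provided the radius of each $(\eps,r)$-flat cluster is restricted by $r\le\eps r_\Omega$, for a suitable $r_\Omega>0$.}

\pf After rescaling, $\varrho$ is $C\eps$-close to an affine function in $C^{3+\alpha}$ on the balls we use. Regard the intersection of a face with $\partial\Omega\times\R$ as one more wall of that face.

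Lemmas 1.2 and 2.1 hold in half-balls, with the same proofs. In (2.1) we give $\xi$ a component along $e$, chosen so that $\varrho\circ\Psi$ is affine. The charts are then $C^{3+\alpha}$, which is enough. The strata are still orthants times subspaces, so 2.2 and 2.3 are unchanged. Displacements are extended by reflection in these charts, so that they preserve the boundary.

On the new wall, add two components to $\cP$. The first is $\varrho(F)$, measured in $|\cdot|_1$. The second is $N\cdot D\varrho(F)$, measured in $|\cdot|_0$. At $\bar F$ both are $O(\eps)$; for the supremum of the first, use $\varrho(F_0)=0$. Their linearizations on the half-model are $u\cdot e$ and $-\partial_e\phi$. Estimate (4.1) persists, because $\|D\varrho(F)-e\|_*\le C\delta$.

The linear problem for $\phi$ is now the scalar Neumann problem in a half-space. Section 3 applies to it, since Proposition 3.1 follows by reflection. In constructing $u$, prescribe both $u\cdot N$ and $u\cdot e$ on the wall; together they determine its normal part. This gives (4.3) and existence.

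In Proposition 5.1, the identities $\varrho(F^1)=\varrho(F^2)=0$ give $|u\cdot e|_1\le C\delta\|u\|$ on the wall. So the normal part of $u$ is again controlled, and the rest of Section 5 is unchanged. Section 6 is local. \qed

In particular, take a configuration of three graphs as in \cite{F}, with disjoint interiors. Assume only that the graphs and their junction are $C^1$ and satisfy the angle and boundary conditions. Then the configuration is $(\eps,r)$-flat for every $\eps$ and suitable $r$. So it has a unique flow, which is graphical for a short time by the bound on $\Lip(G_t-\id)$. When the solution of \cite{F} exists, it belongs to our uniqueness class, and hence equals this flow.

\sect{8. The Liouville property and the optimal exponent.}

\head{8.1. Homogeneous solutions.} Let $M$ have $m\ge4$ labels. Its cross-section orthogonal to the spine is a cone of dimension $k=m-2$. On the link of this cone, consider the form $\int|D\omega|^2d\sigma$ on the $H^1$ functions satisfying (1.2). Its spectrum is discrete, by Rellich's theorem. Write the eigenvalues as $\lambda(\lambda+k-2)$, with $\lambda\ge0$, and call the numbers $\lambda$ the \emph{exponents}.

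A stationary weak solution on the cross-section, with $f=h=0$, is an orthogonal sum of terms $r^\lambda\omega$, with $\omega$ an eigenfunction. Indeed, the other solution of the radial equation has infinite energy at $0$.

Up to rigid motions there are finitely many models. Let $\alpha_*$ be the largest number in $(0,1]$ such that no model has an exponent in $(1,1+\alpha_*)$.

\head{Lemma 8.1.} \emph{There is no exponent in $(0,1)$. If $\lambda\in\{0,1\}$, then $r^\lambda\omega$ is affine on each face.}

\smallskip
We prove this lemma together with Proposition 3.1, by induction on $m$. The proof of Proposition 3.2 for a given model uses Proposition 3.1 only for that model and the models $M^A$. So we may use Proposition 3.2 for models with fewer than $m$ labels.

\pf If $\lambda=0$, then $\omega$ is constant on each face. Let $\lambda>0$.

\emph{The case $k=2$.} The link has four vertices $p_l=r_l/|r_l|$ and six arcs. Let $\theta<\pi$ be the largest length of an arc. On each arc $\omega''=-\lambda^2\omega$. In particular, $r\omega$ is linear on each face if $\lambda=1$.

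For an even permutation $(i,j,q,l)$ of the four labels, let $g$ be the derivative of $\omega_{ij}$ along the arc from $p_q$ to $p_l$. This defines $g$ unambiguously, since exchanging both pairs changes two signs. The condition $B\omega=0$ says that $g$ is continuous at the vertices. Condition (1.2) says that the $\sigma$-weighted sum of the outgoing derivatives of $g$ vanishes at each vertex. Also $g\ne0$. So $\lambda^2$ is an eigenvalue of the form $\int(g')^2d\sigma$ on continuous functions on the link.

This form has the eigenvalue $0$. It has the eigenvalue $1$ with multiplicity at least three: linear functions on $\R^3$ restrict to eigenfunctions, because $\sum\sigma_{ij}\nu_{ij}=0$ at each vertex. The functions vanishing at the vertices form a subspace of codimension four, on which the Rayleigh quotient is at least $(\pi/\theta)^2>1$. By the min-max principle, the fifth eigenvalue is at least $(\pi/\theta)^2$. Thus
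$$\lambda=1\quad\text{or}\quad\lambda\ge\pi/\theta.\eqno(8.1)$$

\emph{The case $k\ge3$.} We use a Bochner argument. Put $\psi=r^\lambda\omega$ and $w=|D\psi|^2$. Away from $0$, the cone agrees locally with a model with fewer labels. So $w$ is locally bounded there, by Proposition 3.2.

Near an interior point of a wall, identify the three faces with one half-space. Then $\sum\sigma_{ij}\psi_{ij}$ is harmonic with zero Dirichlet data, and the differences of the three functions are harmonic with zero Neumann data. So $\psi$ is smooth up to the open walls. Let $D'$ and $\Delta'$ be the gradient and Laplacian along a wall. Then
$$\tfrac12\sum\sigma_{ij}\partial_\nu w_{ij}=\sum\sigma_{ij}\big(D'\psi_{ij}\cdot D'\partial_\nu\psi_{ij}-\partial_\nu\psi_{ij}\,\Delta'\psi_{ij}\big)=0,$$
by (1.2) and because the three conormal derivatives agree. Since $\Delta w=2|D^2\psi|^2$, we get
$$-\int Dw\cdot D\eta\,d\sigma=2\int\eta|D^2\psi|^2d\sigma\eqno(8.2)$$
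for compactly supported Lipschitz functions $\eta$ that vanish near the strata of codimension two in the cone.

These strata have zero capacity. Insert squares of cutoff functions in (8.2), and use $|Dw|\le2|D\psi||D^2\psi|$ and the local bound on $w$. This shows first that $D^2\psi\in L^2_{\rm loc}$ away from $0$. It then shows that (8.2) holds for all $\eta=\eta(r)\ge0$ in $C_c^\infty(0,\infty)$. The function $w$ is homogeneous of degree $2\lambda-2$, so (8.2) becomes
$$(\lambda-1)(2\lambda+k-4)\int\frac{\eta w}{r^2}\,d\sigma=\int\eta|D^2\psi|^2d\sigma\ge(\lambda-1)^2\int\frac{\eta w}{r^2}\,d\sigma .$$
The last inequality keeps only the radial derivative of $D\psi$. If $\lambda<1$, it gives $\lambda\le3-k\le0$, which is impossible. If $\lambda=1$, then $D^2\psi=0$. \qed

\emph{Proof of Proposition 3.1.} Let $z$ be the variable along the spine. Translates of $\psi$ in $z$ and $t$ are solutions. The Caccioppoli inequalities, obtained by testing with cutoffs times $\psi$ and times $\partial_t\psi$, apply to its mollifications in these variables. They show that a derivative $\psi'$ in $(z,t)$ of parabolic order $j$ satisfies
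$$\avg_{Q_\rho}|\psi'|^2\le C\rho^{2(1+\alpha-j)}\quad\text{for large }\rho.$$
For large $j$ even the integral over $Q_\rho$ tends to zero. So $\psi$ is a polynomial in $(z,t)$.

A non-zero derivative of highest order is a stationary solution on the cross-section. Its mean square on large balls is bounded below. For $m\ge4$ this follows from the expansion above. For $m\le3$ it holds because the cross-section is a point or three rays, on which stationary solutions are affine. Therefore $j\le1$, and
$$\psi=\psi_0+\sum z_q\psi_q,$$
where $\psi_0$ and the $\psi_q$ are stationary solutions on the cross-section. They grow at most like $\rho^{1+\alpha}$ and $\rho^\alpha$, respectively. By Lemma 8.1 and $\alpha<\alpha_*$, on each face $\psi_q$ is constant and $\psi_0$ is affine. Lemma 1.1(b) gives $\psi\in\cA$. \qed

This completes the proof of Theorem 1.

\head{8.2. Proof of Theorem 2.} Let $M$ be the regular tetrahedral cone. All its arcs have length $\theta=\arccos(-1/3)$. Put $\lambda=\pi/\theta\in(3/2,2)$, and define a symmetric array by
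$$c_{12}=c_{34}=1,\qquad c_{13}=c_{24}=-1,\qquad c_{14}=c_{23}=0.$$
For an even permutation $(i,j,q,l)$, let $\omega_{ij}=c_{ql}\cos\lambda s$, where $s$ is arc length from $p_q$. This is consistent because $\cos\lambda(\theta-s)=-\cos\lambda s$. It satisfies (1.2) because the rows of $c$ sum to zero, and $\omega'=0$ at the vertices. So $\lambda$ is an exponent, and (8.1) gives $\alpha_*=\lambda-1$.

The function $\omega$ is invariant under the three half-turns that preserve $M$, acting also on the labels. Let $\phi_0$ be $\omega$ times a non-zero, non-negative, invariant cutoff supported in the open faces and in $\{1<r<2\}$. Take the initial cluster parametrized by $\id+\kappa\phi_0N$, with $\kappa>0$ small.

Use $\alpha=1/2$. Section 4 applies with $Z=M$, with a single chart and no cutoffs, and with $\bar F=\id+\kappa\phi_0N$. It gives a solution $F=\id+U$ on $(0,T]$ with $\|U\|_*\le C\kappa$. By Theorem 1(2), this is the flow of the initial cluster. Put $\phi=U\cdot N$. Let $\phi^1$ solve the homogeneous linear system with initial value $\phi_0$. Since $(L\phi,B\phi)=O(\kappa^2)$ in $\mathbb Y$, Proposition 3.3 gives
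$$|\phi-\kappa\phi^1|\le C\kappa^2.\eqno(8.3)$$

By uniqueness, the flow is invariant under the half-turns. So its vertex stays at $0$. Its tangent cone there is an invariant model close to $M$, hence equal to $M$. Thus $\phi$ and $D\phi$ vanish at $0$. Near $0$, the field $U$ is the one constructed from $\phi-\kappa\phi_0$ in Proposition 3.3. That construction shows that $U$ and $DU$ vanish at $0$ as well. For $t\in[T/2,T]$ and $r\le1$ we therefore have $|DU|\le C\kappa r^{1/2}$, and
$$|L\phi|\le C|DU|(|D^2U|+|\partial_tU|)\le C\kappa^2r^{1/2}d^{-1/2},\qquad |B\phi|\le C|DU|^2\le C\kappa^2r .$$

Let $a(r,t)$ be the integral of $\phi(r\,\cdot,t)\,\omega$ over the link, and define $a^1$ in the same way from $\phi^1$. Put $\mathcal L=\partial_r^2+r^{-1}\partial_r-\lambda^2r^{-2}$. The integral of $d^{-1/2}$ over the link is $O(r^{-1/2})$. Integration by parts on the arcs then gives
$$|\partial_ta-\mathcal La|\le C\kappa^2\quad(r\le1,\ T/2\le t\le T),\qquad \partial_ta^1=\mathcal La^1 .$$
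Fix a non-zero $\zeta\ge0$ in $C_c^\infty(T/2,T)$, and put $b(r)=\int\zeta\,(a-\kappa a^1)\,dt$. Integrating by parts in $t$ and using (8.3), we get $|b|+|\mathcal Lb|\le C\kappa^2$ on $(0,1]$. Now
$$\big(r^{2\lambda+1}(r^{-\lambda}b)'\big)'=r^{\lambda+1}\mathcal Lb,$$
and $b,b'$ are bounded. Hence $|(r^{-\lambda}b)'|\le C\kappa^2r^{1-\lambda}$. This is integrable because $\lambda<2$, so $|r^{-\lambda}b|\le C\kappa^2$.

On the other hand, $a^1$ is bounded and its initial value $a^1_0$ is non-negative and non-zero. In terms of the modified Bessel function $I_\lambda$,
$$a^1(r,t)=\int_0^\infty\frac1{2t}\,e^{-(r^2+s^2)/4t}\,I_\lambda\Big(\frac{rs}{2t}\Big)\,a^1_0(s)\,s\,ds .$$
So $a^1\ge cr^\lambda$ for $r\le1$ and $t\in[T/2,T]$. For small $\kappa$ we conclude that
$$\int\zeta\,a\,dt\ge(c\kappa-C\kappa^2)\,r^\lambda\ge c'\kappa\,r^\lambda\qquad(0<r\le1).$$

Suppose the faces were bounded in $C^{1,\beta}$ near $0$ for $t\in[T/2,T]$, with $1+\beta>\lambda$. They are tangent at $0$ to the faces of $M$. So $|\phi_{ij}|=|F\cdot N_{ij}|\le C'r^{1+\beta}$, which contradicts the last inequality as $r\to0$. \qed

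\end{document}
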